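\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\begin{center}
{\bf\Large The Correlation Error of a Hard Sphere System:\\[2mm] Optimal Bounds and Long Times}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract.} Pulvirenti and Simonella proved that, in the Boltzmann--Grad limit, the correlation error of $k$ hard spheres of diameter $\e$ is at most $\e^{\gamma k}$ when $k<\e^{-\alpha}$, for short times and small $\alpha,\gamma>0$. We extend this estimate to every time interval on which the solution of the Boltzmann equation has Gaussian decay, with a small $\alpha$ and with any $\gamma$ below the optimal value. It holds in $L^1$, and pointwise in the positions outside a set of very small measure. An example shows that such a set is needed. For short times there is no exceptional set, and we obtain a bound which is optimal up to a factor $C^k$, jointly in $\e$, $k$ and the distance between the particles.

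\medskip\noindent
{\bf Keywords.} Hard spheres, Boltzmann--Grad limit, correlation error, size of chaos, long time validity.

\tableofcontents

\section{Introduction}

\subsection{Propagation of chaos and the correlation error}

A gas of hard spheres of diameter $\e$ in $\R^3$ is in the Boltzmann--Grad regime when it contains about $\e^{-2}$ particles. Its state is described by the rescaled correlation functions $f_j^\e(t)$. Lanford's theorem \cite{La,GST} says that if these are initially close to $f_0^{\otimes j}$, then for a short time they are close to $f(t)^{\otimes j}$, where
\begin{equation}\label{BE}
(\partial_t+v\cdot\nabla_x)f=\int_{\R^3\times S^2}\big((v-v_*)\cdot\omega\big)_+\big(f(v')f(v_*')-f(v)f(v_*)\big)\,dv_*\,d\omega .
\end{equation}
Here $v'=v-\omega\,\omega\cdot(v-v_*)$ and $v_*'=v+v_*-v'$.

To follow many particles at once, Pulvirenti and Simonella \cite{PS} studied the functions
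\begin{equation}\label{defE}
E_K[g]=\sum_{I\subset K}f_I^\e\,(-g)^{\otimes K\setminus I},\qquad\text{for which}\quad f_J^\e=\sum_{K\subset J}g^{\otimes J\setminus K}E_K[g].
\end{equation}
A set used as an index lists the variables, and $k=|K|$. The \emph{correlation error} $E_K$ corresponds to $g=f_1^\e$. The \emph{Boltzmann error} $E_K^\BB$ corresponds to $g=f$, and the \emph{Enskog error} $E_K^{\mathcal E}$ to the solution $g^\e$ of the Enskog equation. Their main theorem states that all three satisfy
\begin{equation}\label{PS}
\int|E_K(t)|\,dv_K\le\e^{\gamma k}\qquad\text{for }k<\e^{-\alpha},\quad\min_{i\ne j}|x_i-x_j|>\e^\theta,\quad t<t^*.
\end{equation}
The time $t^*$ is short, and their proof requires $\theta<1/4$, $\alpha<1/12$ and $\gamma<1/4-3\alpha$. They leave the optimal exponents aside. They also expect the estimate to hold for all times if the Boltzmann equation does \cite[Section 1.6]{PS}. We address both questions.

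\subsection{The size of chaos: earlier results}

Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS1,BGSS2} proved sharp short time bounds on integrated cumulants, for Gibbs-type data on the torus. These give the correct size of $E_K$ in $L^1$, but no estimate at fixed positions.

Deng, Hani and Ma \cite{DHM} (see also \cite{BGSS3}) derived \eqref{BE} on the whole lifespan of a regular solution. For Gibbs-type data they bound $f_j^\e-f^{\otimes j}$ in $L^1$ by a small power of $\e$, for $j\le|\log\e|$. Their proof contains $L^1$ bounds of the form $\e^{\gamma k}$, with small $\gamma$ and polylogarithmic $k$, for a dynamics in which some collisions are suppressed. They remark that their method should reach $j\le\e^{-\alpha}$, and a rate close to $\e$ for $j=1$. The preprint \cite{OA2} obtains the sharp size of cumulants of fixed order for that modified dynamics, and deduces a central limit theorem for the true one. Short range potentials are treated in \cite{OA1,DJW}. In \cite{DHM,OA2} the passage to the true dynamics costs a fixed power of $\e$, so it does not preserve a bound $\e^{\gamma k}$ for large $k$.

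\subsection{Results on correlation errors}

We describe the results for Gibbs-type data; Section \ref{sec2} covers all the states allowed in \cite{PS}.

\emph{Long times} (Theorem \ref{long}). Suppose that \eqref{BE} has a solution with Gaussian decay on $[0,T]$. For every $\gamma<1$ there is $\alpha>0$ such that the true dynamics satisfies
\[
\|E_K(t)\|_1,\ \|E_K^\BB(t)\|_1\le\e^{\gamma k}\qquad(t\le T,\ k<\e^{-\alpha}).
\]
If $\gamma<1-\theta$, then \eqref{PS} holds for $E_K^\BB$ up to time $T$, outside a set of positions of measure $\e^{Ak}$, with $A$ as large as we wish. The thresholds $1$ and $1-\theta$ are optimal. Under the hypotheses of \cite{PS} the exceptional set cannot be removed (Proposition \ref{counter}).

\emph{Short times} (Theorem \ref{short}). For all $k$, and all positions at mutual distance larger than $\delta\in[\e,1]$,
\begin{equation}\label{sigma}
\int|E_K(t)|\,dv_K\le(C\sigma)^k,\qquad\sigma:=\frac\e\delta\,\min(k,\delta^{-3})^{1/6}.
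\end{equation}
Thus \eqref{PS} holds for every $\alpha$ as soon as $\gamma<1-\theta-\frac16\min(\alpha,3\theta)$. A matching lower bound (Proposition \ref{lower}) shows that no positive $\gamma$ above this threshold is possible.

For long times our $\alpha$ is small and depends on $T$. We do not obtain the full range of $k$ there; see Section \ref{final}.

\subsection{Strategy: backward flows with memory}

We use the backward flows of the BBGKY hierarchy, as in \cite{PS}. From \cite{DHM} we take the idea of cutting time into short layers and expanding further only the correlated part of the state. This produces histories in which some particles are remembered from one layer to the next.

A sign-reversing involution shows that a particle is remembered only if one of its descendants approaches another particle or carries a small factor. This replaces the graph expansion of \cite{PS} and costs no factorial. We then estimate many recollisions in chronological order, following the bullet and target scheme of \cite{PS}. Treating the cross-sections as rates of a branching process removes the loss in the exponents.

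The main point for long times is that histories with a long memory are superexponentially rare. Most of their particles lie in small subtrees, and the first recollision of each subtree is improbable. Later recollisions need not be counted. The argument uses neither a modified dynamics nor the cutting algorithm of \cite{DHM}, and so it also gives another proof of the long time limit in three dimensions.

\subsection{Plan of the paper}

Section \ref{sec2} contains the hypotheses and the statements. Section \ref{sec3} sets up the expansion, and Section \ref{sec4} contains the proofs. Auxiliary estimates and the counterexample are in the appendices.

\section{Assumptions and main results}\label{sec2}

\subsection{The hard sphere system}

Write $z_i=(x_i,v_i)$. Let $\MM_k^x(\delta)$ be the set of $x_K\in\R^{3k}$ with $|x_i-x_j|>\delta$ for $i\ne j$, and let $\MM_k=\MM_k^x(\e)\times\R^{3k}$. A state is an absolutely continuous, symmetric probability measure on $\bigcup_n\MM_n$. It is transported by the hard sphere flow. Its rescaled correlation functions (r.c.f.) are defined by
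\[
\int\phi\,f_j^\e(t)=\e^{2j}\,\mathbb E\sum_{i_1,\dots,i_j\text{ distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_j}(t)\big).
\]
They vanish outside $\MM_j$, and \eqref{defE} is understood on all of $\R^{6k}$. Null sets, such as those leading to grazing or simultaneous collisions, are discarded throughout.

\subsection{Assumptions on the initial state}

Fix $C_0,\beta>0$ and a function $h:\R^3\to(0,1]$ with $h(x+y)\le e^{|y|}h(x)$. The choice $h\equiv1$ is allowed. Put $G(x,v)=C_0h(x)e^{-\beta|v|^2}$. The datum $f_0$ of the kinetic equations may depend on $\e$.

\begin{hyp}\label{H1}
$0\le f_0\le G$ and $f_j^\e(0)\le G^{\otimes j}$ for all $j$. For each $\e$, the second bound also holds with some bounded integrable function in place of $h$.
\end{hyp}

We say that two particles \emph{touch} when their distance is at most $2\e$. Let $c(K)$ be the number of connected components of $K$ for this relation. Let $E_K^0$ be $E_K[f_0]$ at time zero.

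\begin{hyp}\label{H2}
There are $\gamma_0\in(0,1]$ and $\alpha_0\in(0,\infty]$ such that
$|E_K^0|\le\e^{\gamma_0c(K)}G^{\otimes K}$ on $\MM_k$, for all $k<\e^{-\alpha_0}$.
\end{hyp}

\begin{hyp}\label{H3}
$|f_0(x+y,v)-f_0(x,v)|\le|y|\,G(x,v)$ for $|y|\le1$.
\end{hyp}

\begin{hyp}\label{H4}
$h\in L^1$, and \eqref{BE} has a mild solution on $[0,T]$ with datum $f_0$ and $0\le f\le C_0e^{-\beta|v|^2}$.
\end{hyp}

Since $c(K)\le k$, the hypotheses in each part of \cite[Theorem 2.4]{PS} imply those in the corresponding part of Theorem \ref{short} below, with $h\equiv1$ (for $E_K$, take $f_0=f_1^\e(0)$). The Gibbs-type states, whose $n$-particle density is proportional to $(\e^{-2}f_0)^{\otimes n}/n!$ on $\MM_n$, satisfy Hypothesis \ref{H2} with $\gamma_0=1$ and $\alpha_0=\infty$ (Appendix \ref{appA}). The summability condition on $f_0$ and $\nabla_xf_0$ in \cite{DHM} is covered by a weight $h(x)=\sum_{m\in\mathbb Z^3}c_me^{-|x-m|}$ with $\sum c_m<\infty$.

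\subsection{Results}

\begin{thm}[short times]\label{short}
Assume Hypotheses \ref{H1} and \ref{H2}. There are $t^*,C>0$, depending only on $C_0$ and $\beta$, such that for $t\le t^*$, $\e\le1/e$, $\delta\in[\e,1]$ and $1\le k\le\e^{-\alpha_0}/|\log\e|$,
\[
\esssup_{x_K\in\MM_k^x(\delta)}\int|E_K(t)|\,dv_K\le C^k(\e^{\gamma_0}+\sigma)^k,
\]
with $\sigma$ as in \eqref{sigma}. If $h\in L^1$, then also $\|E_K(t)\|_1\le C^k(\e^{\gamma_0}+\e\sqrt k)^k$, with $C$ depending in addition on $\|h\|_1$. The same bounds hold for $E_K^{\mathcal E}$ and, under Hypothesis \ref{H3}, for $E_K^\BB$.
\end{thm}

\begin{thm}[long times]\label{long}
Assume Hypotheses \ref{H1}--\ref{H4}. Let $\theta\ge0$, $0<\gamma<\min(\gamma_0,1-\theta)$ and $A>0$. There are $\alpha,\e_0>0$ such that for $\e<\e_0$, $t\le T$ and $1\le k<\e^{-\alpha}$,
\[
\|E_K(t)\|_1\le\e^{\gamma k},\qquad\|E_K^\BB(t)\|_1\le\e^{\gamma k}.
\]
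Moreover $\int|E_K^\BB(t)|\,dv_K\le\e^{\gamma k}$ for all $x_K\in\MM_k^x(\e^\theta)$ outside a set, depending on $t$, of measure at most $\e^{Ak}$.
\end{thm}

In the next two statements $h=e^{-|x|}$, $\beta=1$ and $\gamma_0=1$.

\begin{prop}[optimality]\label{lower}
There is $C_0$ such that every small $t>0$ admits $c>0$ with the following property. Let $\e$ be small and $k\ge2$ even. If $k\le c\delta^{-3}$ and $\sigma\le c$, then some state satisfying Hypotheses \ref{H1}--\ref{H3} with $\alpha_0=\infty$ has
\[
\esssup_{x_K\in\MM_k^x(\delta)}\int|E_K(t)|\,dv_K\ge(c\sigma)^k .
\]
If $k\le c\e^{-2}$, some such state has $\|E_K(t)\|_1\ge(c\,\e\sqrt k)^k$.
\end{prop}

\begin{prop}[the exceptional set]\label{counter}
Let $f_0=\pi^{-3}e^{-|x|^2-|v|^2}$, so that $f_0(x-tv,v)$ is a global solution of \eqref{BE}. For each $t>0$ there are $C_0,\alpha_0>0$ and states satisfying Hypotheses \ref{H1}--\ref{H4}, as well as the hypotheses of \cite{PS}, such that $\esssup_x\int|E_1^\BB(t)|\,dv\to\infty$ as $\e\to0$.
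\end{prop}

\subsubsection{Comments on the results}

Let $\gamma_0=1$, $\alpha_0=\infty$ and $\int f_0=1$.

(1) For $k=1$, Theorem \ref{short} gives the rate $O(\e)$ in Lanford's theorem, without a logarithm.

(2) By \eqref{defE}, $\|f_j^\e(t)-f(t)^{\otimes j}\|_1\le Cj\e$ for $t\le t^*$ and $j\le\e^{-1}$. This is the size of chaos predicted in \cite[Section 1.2]{PS}. For Gibbs-type data on the torus, short time $L^1$ bounds on $E_K$ of this strength already follow from \cite{BGSS1}. The new part of Theorem \ref{short} is mainly the bound at fixed positions.

(3) For $t\le T$ and any $\gamma<1$, Theorem \ref{long} gives $\|f_j^\e(t)-f(t)^{\otimes j}\|_1\le2j\e^\gamma$ for $j<\e^{-\alpha}$, with $\alpha$ small.

\section{Hierarchies}\label{sec3}

\subsection{The tree expansion}

Backward flows are parametrized by the elapsed time $s$. When we speak of them, ``first'', ``before'' and ``later'' refer to $s$.

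A backward flow of duration $\tau$ starts from $j$ \emph{roots} $z_1,\dots,z_j$ and follows the hard sphere dynamics backwards. At times $s_1<\dots<s_n$ a \emph{creation} takes place. At the $\nu$-th one a \emph{parent} $p_\nu<j+\nu$, in the state $(x,w_0)$, produces the child $j+\nu$ in the state $(x+\e\omega_\nu,v_{j+\nu})$. Put $B_\nu=\omega_\nu\cdot(v_{j+\nu}-w_0)$. If the child overlaps another sphere, the creation is forbidden and $B_\nu=0$. If $B_\nu>0$, the pair scatters at once. For either sign, the two particles then move apart. We say that the creation \emph{kicks} the child, and that it kicks the parent if $B_\nu>0$. All other collisions are \emph{recollisions}.

Let $d\Lambda$ denote Lebesgue measure in the variables $(s_\nu,\omega_\nu,v_{j+\nu})$, summed over the parents. With $Y$ the final configuration, set
\[
Q_{j,n}g(z_J)=\int d\Lambda\,\prod_\nu B_\nu\;g(Y)
\]
on $\MM_j$, and $Q_{j,n}g=0$ elsewhere. Define $|Q_{j,n}|$ in the same way with $|B_\nu|$. We use the following standard facts; for the first three see \cite[Section 3]{PS} and \cite{Si}.

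\step{(F1)} If the r.c.f. at time $t_0$ are bounded by $\prod_ih_1(x_i)e^{-\beta_1|v_i|^2}$, with $h_1\in L^1\cap L^\infty$ and $\beta_1>0$, then $f_j^\e(t_0+\tau)=\sum_nQ_{j,n}f_{j+n}^\e(t_0)$ almost everywhere, for every $\tau>0$.

\step{(F2)} A root and its descendants form a \emph{tree}. Summed over $n$, the measure $d\Lambda$ is the product of the corresponding measures of the $j$ trees.

\step{(F3)} Ignoring recollisions and forbidding no creation gives the \emph{Enskog flow}. If, in addition, each child starts at the position of its parent, we get the \emph{Boltzmann flow}. For short times, the one-root series with tensorized data represent the solutions with Gaussian bounds of the Enskog and Boltzmann equations.

\step{(F4)} By Liouville's theorem and the flux formula, the map $(z_J,(s_\nu,\omega_\nu,v_{j+\nu})_\nu)\mapsto Y$ has Jacobian $\prod_\nu\e^2|B_\nu|$. It need not be injective. However, $N$ equal spheres in $\R^3$ undergo at most $(32N^{3/2})^{N^2}$ collisions \cite{BFK}. Starting from $Y$, a preimage is determined by choosing $n$ times a contact and a sign. Hence
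\begin{equation}\label{crude}
\big\||Q_{j,n}|g\big\|_1\le\e^{-2n}e^{C(j+n)^4}\|g\|_1 .
\end{equation}

\step{(F5)} Let $|w_0|\le R$, and let $w$ be the velocity of a particle kicked by the creation $(\omega,v)$. For $\phi\ge0$ and $q\in\{0,1\}$,
\begin{equation}\label{kick}
\int_{|v|\le R}|B|^q\,\phi(w)\,d\omega\,dv\le CR^2\int\phi(w)\,|w-w_0|^{q-2}\,dw .
\end{equation}
Indeed $w-w_0$ equals $g$, $\omega(\omega\cdot g)$ or $g-\omega(\omega\cdot g)$, where $g=v-w_0$. Under $|\omega\cdot g|^qd\omega\,dg$ on $\{|g|\le2R\}$ these vectors are isotropic, and their length $l$ has density at most $CR^2l^q$. If $\phi$ is the indicator of a set $S$, the right side of \eqref{kick} is at most $CR^2|S|^{(1+q)/3}$.

\subsection{Time layers}

Let $t=L\tau$ and $t_\ell=\ell\tau$. Layer $\ell$ is $[t_{\ell-1},t_\ell]$, and a backward flow crosses it from its top $t_\ell$ to its bottom $t_{\ell-1}$. Choose functions $g_0=f_0,g_1,\dots,g_L$ and thresholds $M_\ell$. Let $Q_j^\ell$ be the series $\sum_nQ_{j,n}$ restricted to at most $M_\ell$ creations in each tree. Define
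\begin{equation}\label{trunc}
\tilde f_j^0=f_j^\e(0),\qquad\tilde f_j^\ell=Q_j^\ell\tilde f^{\ell-1},\qquad e_\ell=g_\ell-Q_1^\ell\big((g_{\ell-1}^{\otimes j})_j\big).
\end{equation}
Let $\tilde E_K^\ell$ be given by \eqref{defE} with $\tilde f^\ell$ and $g_\ell$. We use two choices.
\begin{itemize}
\item[(S)] For Theorem \ref{short}: $L=1$, $M_1=\infty$, and $g_1=g^\e(t)$ or $f(t)$. Then $\tilde f_j^1=f_j^\e(t)$.
\item[(L)] For Theorem \ref{long}: $L$ is a large constant, $g_\ell=f(t_\ell)$, $M_L=\lceil\e^{-5\alpha}\rceil$ and $M_{\ell-1}=M_\ell^{40}$.
\end{itemize}

\subsection{Histories and their cancellation}

Insert \eqref{trunc} in the definition of $\tilde E_K^\ell$, and expand $\tilde f^{\ell-1}$ by \eqref{defE}. By (F2),
\begin{equation}\label{rec}
\tilde E_K^\ell=\sum_{I\sqcup O\sqcup Z=K}(-1)^{|O|+|Z|}\,e_\ell^{\otimes Z}\int d\Lambda\prod_\nu B_\nu\sum_{H\subset S(I)}g_{\ell-1}^{\otimes S(I\cup O)\setminus H}\,\tilde E_H^{\ell-1}.
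\end{equation}
The integral runs over one tree, with at most $M_\ell$ creations, for each root in $I\cup O$, and $S(I)$ is the set of particles in the trees of $I$. The trees in $I$ are \emph{coupled}: together they form one hard sphere system. Each tree in $O$ is \emph{detached} and forms a system by itself. The roots in $Z$ are \emph{defective} and die at once. At the bottom of the layer the particles in $H$ survive and the others die.

Iterating \eqref{rec} gives an integral over \emph{histories}. A history has sets $H_L=K,H_{L-1},\dots,H_0$ of survivors, and each member of $H_\ell$, $\ell\ge1$, has one of the three statuses above. Its \emph{weight} is, up to sign, the product of all the $B_\nu$, of a factor $e_\ell$ or $g_{\ell-1}$ for each death, and of $E_{H_0}^0$. The last factor is only evaluated on configurations without overlaps. We keep the word tree for a single layer, and call \emph{family} a member of $K$ with its descendants in all layers.

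A history is \emph{admissible in layer $\ell$} if each member of $H_\ell$ satisfies at least one of the following conditions:
\begin{itemize}
\item it is defective;
\item its tree contains a member of $H_{\ell-1}$;
\item its tree touches another tree during the layer.
\end{itemize}
It is \emph{admissible} if this holds in all layers.

\begin{lem}\label{cancel}
$|\tilde E_K^\ell|$ is at most the integral of the absolute weights of the admissible histories with $\ell$ layers.
\end{lem}

\noindent{\bf Proof.} In \eqref{rec}, fix $Z$, the parameters of all trees and the set $H$, and consider the sum over $I$. Run the flow. All trees are initially \emph{fresh}. A tree stops being fresh at the first time it touches another tree which is coupled or which was fresh until that time. Let $U$ be the set of trees that remain fresh and contain no particle of $H$.

If $U\ne\emptyset$, move its smallest element from $I$ to $O$, or from $O$ to $I$. This tree touches no coupled tree, so no trajectory and no $B_\nu$ changes. Since it is always fresh, its status plays no role in the rule for freshness, and $U$ does not change either. We have an involution which reverses the sign. Only terms with $U=\emptyset$ remain, and they are admissible in layer $\ell$. Take absolute values and iterate. \qed

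For a history, let $n$ be the number of creations, and set
\[
N=k+n,\qquad P=\sum_{\ell\ge1}|H_\ell|\le LN,\qquad\HH=\sum_{b=1}^N|v_b|^2 .
\]
We call $P$ the \emph{memory}. The $v_b$ are the velocities of the roots and those chosen at the creations. By conservation of energy, $\HH$ is also the sum of the squared velocities at the ends of all lives, and it bounds the sum of the squared velocities at any time. Finally, let $d$ be $c(H_0)$ plus the number of defective particles.

\section{Proof}\label{sec4}

Put $\eta=\e^{\gamma_0}\ge\e$. Constants $C,c$ may depend on the data of the theorem, including $T$, but not on $\e,k,\delta,L$ or the parameter $\lambda$ below. Constants $C_*$ may also depend on $L$ and $\lambda$. In case (S) we take $T=1$.

\subsection{Basic estimates}

We dominate the histories by a branching process. Fix $\beta'>0$, $\lambda\ge1$, the positions $x_K$, and vectors $u_i$ with $|u_i|\le1$, $i\in K$. Let $\mu$ be the probability density proportional to $e^{-\beta'|v|^2/8}$.
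\begin{itemize}
\item Root $i$ has velocity $u_i+\tilde v_i$, where $\tilde v_i$ has law $\mu$.
\item Each particle carries an independent Poisson process of points $(s,\omega,\tilde v,y)$, $y>0$, with intensity $\lambda\mu(\tilde v)\,ds\,d\omega\,d\tilde v\,dy$. In family $i$, such a point produces the creation $(\omega,u_i+\tilde v)$ at time $s$ if $y<|B|$.
\item Survivals and statuses are decided by independent fair dice with at most four faces.
\end{itemize}
The process is discarded if two coupled roots overlap. Let $\PP$ be its law, and let $\Xi_i$ collect $\tilde v_i$ and the Poisson processes and dice of family $i$. Run alone, this family is the Galilean boost by $u_i$ of a motion determined by $x_i$ and $\Xi_i$. We call it the \emph{isolated} family.

\begin{lem}\label{process}
If $\lambda\sqrt{\tau t}\le c$, then on histories with given $n$ and $P$,
\[
\prod_\nu|B_\nu|\,e^{-\beta'\HH}\,dv_K\,d\Lambda\le C^{P+n}\lambda^{-n}e^{-\beta'\HH/2}\,d\PP .
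\]
The same holds with $v_K$ fixed on both sides, and for the Enskog flow.
\end{lem}

\noindent{\bf Proof.} At most $2(P+n)$ dice are thrown, and $\mu(v-u_i)\ge ce^{-\beta'|v|^2/4}$. So the density of $\PP$ is at least
\[
c^{P+n}\lambda^n\prod_\nu|B_\nu|\,e^{-\beta'\HH/4}\exp\Big(-C\lambda\int_0^t\sum_{b\text{ alive}}(1+|v_b(s)|)\,ds\Big).
\]
The time integral of the number of living particles is at most $\tau(P+n)$. By Cauchy--Schwarz, the integral in the exponent is at most $2\sqrt{\tau t}\,(P+n+\HH)$. \qed

For a single family, let $\II$ be the event that two of its particles touch. In this definition a parent and its child are disregarded from the creation until, and excluding, the next kick of either of them or the end of the layer, whichever comes first. The next two lemmas are proved in Appendix \ref{appC}.

\begin{lem}\label{internal}
For one root in any given state, and $R\ge1$,
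$\PP(\II,\ N\le R,\ \HH\le R^2)\le C_*R^9\e$. The same holds for the Enskog flow.
\end{lem}

\begin{lem}\label{defect}
There are $C,\beta_1>0$ such that, for $\tau$ small (and $\e$ small in case (L)),
$|g_\ell|\le Che^{-\beta_1|v|^2}$ and $|e_\ell|\le C\e\,he^{-\beta_1|v|^2}$.
\end{lem}

The roots travel a total distance at most $t\sqrt{k\HH}\le\beta_1\HH/2+Ck$. Hence, for some $\beta'>0$ which we now fix,
\begin{equation}\label{weight}
|\text{weight}|\le C^N\eta^{d}\,h^{\otimes K}e^{-\beta'\HH}\prod_\nu|B_\nu|\qquad\text{if }|H_0|<\e^{-\alpha_0}.
\end{equation}
In case (L) we shall always have $N<\e^{-\alpha_0}$. In case (S), if $|H_0|\ge\e^{-\alpha_0}$, we use $|E_{H_0}^0|\le(2G)^{\otimes H_0}$ and $1\le e^{|H_0|}\eta^k$. So \eqref{weight} always holds with $\min(d,k)$ in place of $d$.

\subsection{Plan of the proof}

Step 1 extracts a small factor from each root. Its bound is summable when the memory $P$ is not much larger than $n$, which suffices for short times. Step 2 disposes of the histories with a long memory. Step 3 compares $\tilde f_j^L$ with the true correlation functions.

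\subsection{Step 1: Many external recollisions}

Let $w_{n,P}(x_K)$ be the total absolute weight of the admissible histories with given $n$ and $P$, integrated over $v_K$.

\begin{prop}\label{external}
Let $\lambda$ be a large constant and $\lambda\sqrt{\tau t}\le c$. Put $D_{n,P}=C_*^kC^{P-n}e^{-4n}$, with suitable $C\ge2$ and $C_*$. Then
\[
w_{n,P}\le D_{n,P}\,(\eta+\sigma)^k\quad\text{on }\MM_k^x(\delta).
\]
If $h\in L^1$, then $\|w_{n,P}\|_1\le D_{n,P}(\eta+\e\sqrt k)^k$. Moreover the absolute weight of all histories with given $n,P$, admissible or not, has integral at most $D_{n,P}$.
\end{prop}

\noindent{\bf Proof.} We obtain the bounds with $C_*^kC^{P+n}\lambda^{-n}$ and then take $\lambda=e^4C^2$. Lemma \ref{process} and \eqref{weight} give the last claim, and also the first one if $\sigma>1$. So let $\sigma\le1$, and take the $u_i$ independent and uniform in the unit ball.

\step{(a) Reduction.} Let $s_i^*$ be the first time at which family $i$ touches another family, with $s_i^*=\infty$ if there is none. Up to and including this time, family $i$ coincides with its isolated version, and the others move as if it were absent. Indeed a collision between two families, or a creation in one forbidden by the other, is preceded by a touch.

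Let $K_0=\{i:s_i^*<\infty\}$, and let $K_1$ be the set of the other roots for which $\II$ occurs. In an admissible history every remaining family contains a defective particle or a whole component of $H_0$. So $d\ge k-|K_0|-|K_1|$.

Fix $K_0$, $K_1$, $N$ and $\mathcal H_0=\lceil\HH\rceil$, and put $W=N+\sqrt{N\HH_0}$. At all times $\sum_b(1+|v_b(s)|)\le W$. It suffices to show that the corresponding event has probability at most
\begin{equation}\label{goal}
C_*^k\,e^{CW}\sigma^{|K_0|}\e^{|K_1|},
\end{equation}
because $\sum_{\HH_0}e^{CW-\beta'\HH_0/2}\le C^N$.

\step{(b) Early touches.} Consider all trajectories up to time $s$, together with the segments joining each child to its parent and one segment for each first touch. Their total length is at most $3W(s+\e)$. If $s_i^*\le s$, this set connects $x_i$ to another root, so it has length at least $\delta/2$ in the ball of radius $\delta/2$ about $x_i$. These balls are disjoint. Thus the $p$-th smallest $s_i^*$ satisfies $\delta/(s_i^*+\e)\le6W/p$, and
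\[
\prod_{i\in K_0}\max\Big(1,\frac\delta{s_i^*+\e}\Big)\le\frac{(6W)^{|K_0|}}{|K_0|!}\le e^{6W}.
\]
Let $R_i$ be the least power of two which bounds the number of particles in family $i$, the quantity $(\sum_b|v_b-u_i|^2)^{1/2}$ over that family, and $\delta/(s_i^*+\e)$. Then $\prod_iR_i\le e^{CW}$. So there are at most $e^{CW}$ possible sequences $(R_i)$, and we fix one.

The conditions on $K_1$ depend only on the $\Xi_i$. By Lemma \ref{internal} they have probability at most $\prod_{i\in K_1}C_*R_i^9\e$. From now on all the $\Xi_i$ are fixed.

\step{(c) Ordering.} We select a set $\mathcal S\subset K_0$ of $m\ge|K_0|/2$ \emph{bullets}, such that
\begin{equation}\label{bullets}
\text{each $i\in\mathcal S$ touches at time $s_i^*$ some $j$ with $j\notin\mathcal S$ or $s_j^*<s_i^*$.}
\end{equation}
To do so, among families with a common value of $s_i^*$, join those which touch at that time. Select the isolated vertices and, in every other component, the larger colour class of a spanning tree. Fix $\mathcal S$, at a cost $2^k$, and fix the $u_j$ with $j\notin\mathcal S$.

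Let $\pi$ be the measure on pairs $\xi=(i,u)$, $i\in\mathcal S$, which on the $i$-th copy of the unit ball is $R_i^{-11}$ times the uniform law. List the bullets in the lexicographic order of $(s_i^*,i)$, obtaining $\xi_p=(i_p,u_{i_p})$, $1\le p\le m$.

Given $\xi_1,\dots,\xi_{p-1}$, run the process without the remaining bullets. Stop it if it violates the bounds $N$ or $\HH_0$. Call its particles \emph{targets}. Up to time $s_{i_p}^*$ they move as in the full process. For $\xi=(i,u)$, let $T_p(\xi)$ be the first time $s\ge\delta/R_i-\e$ at which the isolated family $i$, boosted by $u$, touches a target. Here the isolated family is stopped when it violates the first two bounds defining $R_i$. By \eqref{bullets}, $T_p(\xi_p)=s_{i_p}^*$. We prove in (d) that
\begin{equation}\label{mass}
\pi\{T_p<\infty\}\le F:=C_*W\sigma^2 .
\end{equation}

Order the pairs $\xi$ lexicographically by $(T_p(\xi),i,u)$, and let $y_p$ be the $\pi$-measure of those preceding $\xi_p$. Given $\xi_1,\dots,\xi_{p-1}$, the map $\xi_p\mapsto y_p$ sends $\pi$, restricted to $\{T_p<\infty\}$, to Lebesgue measure on a subinterval of $[0,F]$. If $T_p(\xi)\le s_{i_p}^*$, then $T_{p+1}(\xi)\le T_p(\xi)$, since up to that time targets are only added. Hence $y_1\le\dots\le y_m$. By Fubini's theorem the possible sequences have $\pi^{\otimes m}$-measure at most $F^m/m!$. Their probability is therefore at most
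\[
\prod_iR_i^{11}\;\frac{F^m}{m!}\le e^{CW}(C_*\sigma^2)^m,
\]
which gives \eqref{goal}.

\step{(d) One bullet.} In each time interval $[s,s+\e]$, $s\in\e\mathbb N$, the paths of the targets can be cut into at most $W$ arcs of length at most $\e$. Let $y$ be a point of one arc, and put $\bar s=\max(s,\delta)$.

If a given particle of family $i$ touches the target on this arc, then $su$ lies in a ball of radius $CR_i\e$. The restriction on the time gives $\max(s,\e)\ge\bar s/(3R_i)$. Since there are at most $R_i$ particles, the probability of such a $u$ is at most $CR_i^7\e^3\bar s^{-3}$. It vanishes unless $|x_i-y|\le CR_i\bar s$. The $x_i$ are $\delta$-separated, so
\[
\sum_iR_i^{-4}\,\mathbf 1_{|x_i-y|\le CR_i\bar s}\le C\sum_i\min\Big(1,\frac{\bar s}{|x_i-y|}\Big)^4\le C\min\Big(k,\frac{\bar s^3}{\delta^3}\Big).
\]
Summing over arcs and intervals,
\[
\pi\{T_p<\infty\}\le CW\e^2\Big(\e\delta^{-3}+\int_0^T\min(ks^{-3},\delta^{-3})\,ds\Big)\le C_*W\sigma^2 .
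\]
This is \eqref{mass}.

\step{(e) The $L^1$ bound.} We may assume $\e\sqrt k\le1$. Take $u_i=0$, and let the $x_i$ be independent with density $h/\|h\|_1$. Repeat the argument with $x_i$ in the role of $u_i$, omitting all conditions that involve $\delta$. In (d), $x_i$ must lie in one of $R_i$ balls of radius $CR_i\e$. So \eqref{mass} holds with $F=C_*Wk\e^2$. \qed

\subsection{Step 2: Histories with a long memory}

We are now in case (L). Fix $\lambda$ as in Proposition \ref{external}, and then $L$ so large that $\lambda T/\sqrt L\le c$ and Lemma \ref{defect} applies.

\begin{prop}\label{memory}
For every $\kappa>0$ there is $a\in(0,\min(1,\alpha_0))$ such that the following holds for $\e$ small. Let $n\ge8Lk$ and $N\le\e^{-a}$. Consider the histories with at most $L$ layers, $k$ roots, $n$ creations and $P\ge n$, which are admissible in every layer except possibly the top one. Their total absolute weight, integrated over $z_K$, is at most $\kappa^n$.
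\end{prop}

\noindent{\bf Proof.} Label the particles in order of creation. At a cost $C_*^n$, fix the number of layers and, for each label, its survival and status at each layer boundary. Let
\[
d\mathfrak m=h^{\otimes K}e^{-\beta'\HH}\,dz_K\,d\Lambda .
\]
There are at most $N^n$ sequences of parents and the times have volume at most $T^n/n!$, so $\int d\mathfrak m\le C_*^n$. The sum of $B_\nu^2$ over the $\nu$-th parent is at most $2(N+\HH)(1+|v_{k+\nu}|^2)$, so also $\int\prod B_\nu^2\,d\mathfrak m\le C_*^n$.

Let $\kappa_1>0$ be small. Call a set of histories \emph{negligible} if one of the measures $\mathfrak m$ and $\prod B_\nu^2\,\mathfrak m$ gives it mass at most $(C_*\kappa_1)^n$. By \eqref{weight} and Cauchy--Schwarz, its weight is then at most $(C_*\sqrt{\kappa_1})^n$. Choose, in this order, an integer $D\ge\kappa_1^{-8L}$,
\[
\rho=\frac1{11L(D+1)},\qquad\rho'=\kappa_1^{1/\rho},
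\]
and $a$ much smaller than $\rho$ and $\rho'$. Put
\[
V=\e^{-a},\qquad r=\e^{3/4},\qquad\Delta=\frac r{4V}.
\]
Histories with $d\ge\rho n$ have weight at most $(C_*\eta^\rho)^n$. We cover all the others by a fixed number of negligible sets.

\step{(a) Large energies.} The set $\{\HH>V^2\}$ has $\mathfrak m$-measure at most $C_*^ne^{-\beta'V^2/2}$ and is negligible, since $n\le V$. From now on $\HH\le V^2$, so all speeds are at most $V$.

\step{(b) Large subtrees.} Represent a history by a plane binary forest. Each creation is a node, which ends an edge of the parent and starts two edges, one for the parent and one for the child. Let $|\nu|$ be the number of nodes in the subtree of $\nu$, including $\nu$. Call $\nu$ \emph{large} if $|\nu|>D$, and \emph{small} otherwise.

There are at most $4^N$ forests. For each of them, integration from the leaves shows that the compatible times have volume at most $T^n/\prod_\nu|\nu|$. Hence histories with more than $n/(8L)$ large nodes are negligible.

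\step{(c) Crowded times.} A particle is \emph{crowded} if another living particle is within distance $r$. A time is \emph{crowded} if at least $\rho'n$ particles are. At a creation, both notions refer to the configuration without the child. We claim that histories with a creation at a crowded time are negligible.

Let this creation occur at time $s_0$, after $n'$ others. Fix $s_0$ and $n'$, and for each of the first $n'$ creations fix the parent, the layer and the sign of $B_\nu$. These choices and the integration over the remaining creations cost $V^{Cn}$. It suffices to prove that, for histories stopped at $s_0$,
\begin{equation}\label{slice}
\int h^{\otimes K}\prod_{\nu\le n'}B_\nu^2\;\mathbf 1_{s_0\text{ crowded}}\;dz_K\,d\Lambda\le V^{Cn}\e^{\rho'n/8}.
\end{equation}
Let every particle move freely before its birth and after its death, and let $Y$ be the configuration of all $k+n'$ particles at time $s_0$. As in (F4), the map from the parameters to $Y$ has Jacobian $\prod\e^2|B_\nu|$. The second factor $|B_\nu|$ in \eqref{slice} will pay for its multiplicity.

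We use a convexity argument of virial type; see \cite{De,Se} for related inequalities. The function $\Phi(s)=\sum_{b<b'}|x_b(s)-x_{b'}(s)|$ is convex between collisions. At a collision with normal relative speed $|B|$, the term of the colliding pair contributes $2|B|$ to the jump of $\Phi'$. Each third particle $b''$ contributes a nonnegative amount, because the gradient of $|\cdot-x_{b''}|$ is monotone. Since $|\Phi'|\le N^2V$, the sum of $|B|$ over all collisions is at most $N^2V$.

Let $S_\nu$ be the sum of $|B|$ over the recollisions of child $\nu$ with its parent before $s_0$. Then $[S_\nu,S_\nu+|B_\nu|)\subset[0,3V^3]$, and we write $|B_\nu|$ as the integral of $d\vartheta_\nu$ over this interval. Fix all the $\vartheta_\nu$, at a cost $V^{Cn}$.

Now $Y$ determines the history. Indeed, run the motion from $s_0$ back to $s=0$. The fixed discrete data say from which time on each particle interacts, and with which others. Remove child $\nu$ at the first contact with its parent at which the running sum of their normal relative speeds exceeds $\vartheta_\nu$. The pair scatters at that contact if and only if $B_\nu>0$. This rule is deterministic and commutes with translations. So we must bound $\e^{-2n'}\int h^{\otimes K}dY$ over the configurations $Y$ which occur.

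We do this by chronological clustering, as in \cite{BGSS1,BGSS2}, but we start from the close pairs. Take a spanning forest of the graph of pairs at distance at most $r$ in $Y$. It has $q\ge\rho'n/2$ edges. Then go through the collisions and creations from $s_0$ to $0$, adding an edge whenever one of them joins two components. Every final component contains a root, so there are at least $n'$ edges in all.

Fix this ordered forest and the velocities in $Y$, at a cost $V^{Cn}$. Use as variables the differences of positions along the edges, and one position in each component. Each of the first $q$ differences lies in a ball of radius $r$. Until a later edge is added, the two components that it joins evolve separately. Thus, given the previous differences, its difference lies within $\e$ of a curve of length at most $2VT$. The remaining positions are integrated against the factor $h$ of one root in each component. The result is at most
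\[
V^{Cn}\e^{-2n'}r^{3q}\e^{2(n'-q)}=V^{Cn}\e^{q/4},
\]
which proves \eqref{slice}.

\step{(d) Degenerate nodes.} A node is \emph{degenerate} if its parent is crowded, or if its time is within $r$ of a layer boundary. At a time which is not crowded there are at most $\rho'n$ crowded parents, whatever the earlier history. So, outside the set in (c), having $\rho n$ nodes of the first kind has $\mathfrak m$-measure at most $C_*^n(\rho')^{\rho n}$. Having $\rho n$ nodes of the second kind has measure at most $C_*^nr^{\rho n}$. Both sets are negligible.

A node is \emph{good} if neither it nor a node immediately below it is degenerate. We may assume that at most $4\rho n$ nodes are not good. During the time $\Delta$ after a good node, its two particles are alive and within $r$ of each other, so they create nothing. All other particles stay at distance at least $r-2V\Delta-(N+1)\e>2\e$ from them.

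Call \emph{encounter} any touch, except that of the two particles of a good node $\nu$ during $[s_\nu,s_\nu+\Delta)$. Every recollision, every touch between different trees and every touch at the final time is an encounter. The particles of a good node have no encounter during $[s_\nu,s_\nu+\Delta)$.

\step{(e) Many small subtrees have an encounter.} The \emph{shadow} of a node consists of the edges which it starts for the particles it kicks, and of all edges below these. Two shadows are nested or disjoint. A \emph{bush} is a maximal shadow of a small node. Its nodes are that node and those lying in its shadow. A bush holds at most $D+1$ particles. The number of living particles outside the bushes increases only at large nodes, so it is at most $k+n/(8L)\le n/(4L)$.

Since $P\ge n$, some $H_\ell$ with $\ell\ge1$ has at least $n/L$ elements, and it is not the top one. Its members meet at least $3n/(4L(D+1))\ge8\rho n$ bushes. By admissibility, each of these bushes has an encounter, or a defective particle, or a particle forming a component of $H_0$ by itself. As $d<\rho n$, at least $3\rho n$ bushes have an encounter and only good nodes.

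Apply the selection \eqref{bullets} to these bushes and their first encounters. We obtain $m\ge\rho n$ bullets, with first encounter times $s_1^*\le\dots\le s_m^*$. The partner in each of these encounters lies in the same bush, or in a strictly earlier bullet, or in no bullet.

For the $p$-th bullet, let $b$ be its particle in that encounter and $b'$ the partner. Let $\nu_p$ be the last kick received by $b$, which is a node of the bush. If $b'$ is in the same bush, name the two so that $b'$ has received no later kick. Then $b$ moves freely from $\nu_p$ to the encounter, during a time at least $\Delta$. If $b'$ is in the shadow of $\nu_p$, it is the other particle of $\nu_p$ and also moves freely.

\step{(f) Integration.} At a cost $V^{Cn}$, fix the parents, the signs of all $B_\nu$, and the list of the $\nu_p$ with their particles $b,b'$. Fix all continuous variables except the pairs $\xi_p=(\omega_{\nu_p},v_{k+\nu_p})$.

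Delete the shadows of $\nu_p,\dots,\nu_m$. They have no recollision before $s_p^*$, so up to that time the remaining particles move as before. Their motion is determined by $\xi_1,\dots,\xi_{p-1}$. It includes the state $(x,w_0)$ of the parent on arrival at $\nu_p$.

If $b'$ is in the shadow of $\nu_p$, the relative speed at $\nu_p$ is at most $2\e/\Delta$. Otherwise $b'$ is among the remaining particles, and the velocity $w$ of $b$ satisfies
\[
|x-sw-x_{b'}(s_{\nu_p}+s)|\le3\e\qquad\text{for some }s\ge\Delta .
\]
On a time interval of length $\e/V$ near $s$, this confines $w$ to a ball of radius $C\e/s$. So $w$ lies in a set of volume at most $CV\e^2\Delta^{-2}\le CV^3\e^{1/2}$. By \eqref{kick}, in both cases $\xi_p$ lies in a set of measure at most $CV^3\e^{1/6}$, determined by $\xi_1,\dots,\xi_{p-1}$.

Integrating in the order $\xi_m,\dots,\xi_1$, we find that the remaining histories have $\mathfrak m$-measure at most $V^{Cn}\e^{\rho n/6}$. They are negligible as well. The constants $C_*$ do not depend on $\kappa_1$, so the proposition follows. \qed

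\subsection{Step 3: Removal of the truncation}

Take $\kappa\le e^{-4}$ and the corresponding $a$, and then $\alpha$ so small that $M_0\le\e^{-a}$. All the histories below have at most $M_0$ particles.

\begin{prop}\label{remove}
For $\e$ small, $0\le\ell\le L$ and $j\le M_\ell^{1/5}$, we have
$\|f_j^\e(t_\ell)-\tilde f_j^\ell\|_1\le e^{-M_\ell}$.
\end{prop}

\noindent{\bf Proof.} The case $\ell=0$ is trivial. Put $M=M_\ell$. By induction, the error at time $t_{\ell-1}$ is at most $e^{-M^{40}}$ for all orders up to $M^8$.

\step{(a) An a priori bound.} We claim that
\begin{equation}\label{apriori}
\big\||Q_{j,n}|f_{j+n}^\e(t_{\ell-1})\big\|_1\le C_*^je^{-3n}\qquad(j+n\le M^8).
\end{equation}
By \eqref{crude}, we may replace $f^\e(t_{\ell-1})$ by $|\tilde f^{\ell-1}|$, with an error at most $e^{-M^{39}}$. By \eqref{defE} and Lemma \ref{cancel}, we then get histories with $n'\ge n$ creations which are admissible below the top layer. Those with $P\le n'$ or $n'<8Lj$ contribute at most $C_*^je^{-4n'}$, by the last claim of Proposition \ref{external}. The others contribute at most $\kappa^{n'}$, by Proposition \ref{memory}. Summing over $n'$ gives \eqref{apriori}.

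\step{(b) Backward clusters.} Consider the true gas, and $j$ of its particles at a time $t'\in[t_{\ell-1},t_\ell]$. Their \emph{backward cluster} \cite{APST,PS2} is built by going back to $t_{\ell-1}$ and adjoining every particle that collides with a current member. It is the union of the clusters of the single particles. The members, each taken from the time it joins, form a backward flow with all $B_\nu>0$, which ends on particles of the gas. By (F4), clusters of size $j+n$ contribute at most $|Q_{j,n}|f_{j+n}^\e(t_{\ell-1})$ to $f_j^\e(t')$, where the flow has duration $t'-t_{\ell-1}$.

Let $\mathcal N$ be the number of particles of the gas. Let $\GG$ be the event that $\mathcal N\le\e^{-3}$ and that every one-particle cluster, for every $t'$ in the layer, has at most $M^6$ members. When a cluster first exceeds this size, two particles have just collided, and it has at most $2M^6$ members. Prolonging one of the two freely up to $t_\ell$ gives a backward flow of duration $\tau$ with one root. By \eqref{apriori}, this has probability at most $C_*\e^{-2}e^{-3M^6}$.

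Hypothesis \ref{H1} gives $\mathbb E\,2^{\mathcal N}\le e^{C\e^{-2}}$. Hence $\GG$ fails with probability at most $e^{-5M^6/2}$, and $\mathbb E(\e^2\mathcal N)^{2j}\le C^j$ for $j\le\e^{-2}$. Let $f_j^\GG$ be the r.c.f. of the state restricted to $\GG$. By Cauchy--Schwarz, at all times,
\begin{equation}\label{good}
\|f_j^\e-f_j^\GG\|_1\le e^{-M^6}\qquad(j\le M^2).
\end{equation}

\step{(c) The remainder.} By Liouville's theorem and Hypothesis \ref{H1}, the $n$-particle density of the restricted state at time $t_{\ell-1}$ is at most $(C\e^{-2}he^{-\beta|v|^2/2})^{\otimes n}/n!$. So (F1) applies to $f^\GG$. The series is finite, and its terms are absolutely integrable by \eqref{crude}.

Let $j\le M^{1/5}$. In each term omitted from $Q_j^\ell$, stop at the first creation by which some tree exceeds $M$ creations. There are then $j'\le3M^{6/5}$ particles. The sum over all continuations is $f_{j'}^\GG$ at that time. It is nonnegative, and by (b) it is bounded by the absolute series with at most $j'M^6\le M^8$ particles. Hence
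\begin{equation}\label{remainder}
\big\|f_j^\GG(t_\ell)-Q_j^\ell f^\GG(t_{\ell-1})\big\|_1\le\sum_{M<n\le M^8-j}\big\||Q_{j,n}|f_{j+n}^\e(t_{\ell-1})\big\|_1\le e^{-2M}.
\end{equation}
To avoid boundary values of $f_{j'}^\GG$ in this argument, stop instead at the next point of a time grid. There (F4) allows us to use relations valid almost everywhere. The terms with a further creation before that point vanish as the mesh tends to zero, by dominated convergence.

Finally, $Q_j^\ell$ involves at most $2M^{6/5}$ particles, so by \eqref{crude} it amplifies $L^1$ errors by at most $e^{M^5}$. Combining \eqref{good}, \eqref{remainder} and the induction hypothesis,
\[
\|f_j^\e(t_\ell)-\tilde f_j^\ell\|_1\le e^{-M^6}+e^{-2M}+e^{M^5}\big(e^{-M^6}+e^{-M^{40}}\big)\le e^{-M}.
\]
\qed

\subsection{Completion of the proofs}

We pass from one centring to another by the identity
\begin{equation}\label{centre}
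E_K=\sum_{I\subset K}(-E_1[g])^{\otimes I}\,E_{K\setminus I}[g].
\end{equation}

\noindent{\bf Proof of Theorem \ref{short}.} In case (S) we have $P=k$, and $\tilde E_K^1$ is the Enskog or the Boltzmann error. Choose $t^*\le c/\lambda$ so small that Lemma \ref{defect} applies. Use Lemma \ref{cancel} and sum Proposition \ref{external} over $n$. This gives the bounds for $E_K^{\mathcal E}$ and $E_K^\BB$. For $k=\delta=1$ the bound is $C\eta$. Since $\sigma$ is nondecreasing in $k$, \eqref{centre} with $g=g^\e$ gives the bounds for $E_K$. \qed

\noindent{\bf Proof of Theorem \ref{long}.} Fix $\zeta>0$ with $\gamma+3\zeta<\min(\gamma_0,1-\theta)$. Put $n_0=\zeta'k|\log\e|$, where $\zeta'>0$ is so small that $C^{Ln_0}\le\e^{-\zeta k}$ for the constant $C$ of Proposition \ref{external}. For small $\e$ we have $n_0\ge8Lk$. Choose $\kappa\le e^{-4}$ with $\kappa^{n_0}\le\e^{(A+3)k}$, and then $a$ and $\alpha\le\zeta$ as in Steps 2 and 3.

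By Lemma \ref{cancel}, $|E_K^\BB(t)|\le E'+E''$. Here $E'$ collects the admissible histories with $P\le n$ or $n\le n_0$, and $E''$ collects the other admissible histories and $|E_K^\BB(t)-\tilde E_K^L|$. Since $P\le L(k+n)$, Proposition \ref{external} gives
\[
\|E'\|_1\le C_*^k\e^{-\zeta k}(\eta+\e\sqrt k)^k,\qquad\int E'\,dv_K\le C_*^k\e^{-\zeta k}(\eta+\e^{1-\theta}k^{1/6})^k\ \text{ on }\MM_k^x(\e^\theta).
\]
Both bounds are at most $\e^{(\gamma+\zeta)k}$. By Propositions \ref{memory} and \ref{remove},
\[
\|E''\|_1\le2\kappa^{n_0}+C^ke^{-M_L}\le\e^{(A+2)k}.
\]
So $\|E_K^\BB(t)\|_1\le2\e^{(\gamma+\zeta)k}$, and \eqref{centre} gives the bound on $E_K$. The pointwise statement follows from Chebyshev's inequality for $\int E''dv_K$. \qed

\subsection{Optimality}

\noindent{\bf Proof of Proposition \ref{lower}.} Let $\bar f_0=\psi(x)\mathbf 1_{|v|\le1}$, where $0\le\psi\le1$ is smooth, compactly supported and equal to $1$ for $|x|\le2$. Take the second state of Appendix \ref{appA} with this profile. Its r.c.f. $\bar f_j$ factorize over groups of particles which do not touch. Keeping each particle independently with probability $\xi\in[1/2,1]$ gives a state with r.c.f. $\xi^j\bar f_j$, which satisfies our hypotheses with $f_0=\xi\bar f_0$.

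The proof of Theorem \ref{short} uses only the series and bounds on moduli. So $\xi^{-k}E_K(t)$ extends holomorphically to $|\xi|<2$, with the bound $(C\sigma)^k$. Its value at $\xi=0$ is the term $E^{(0)}$ without creations. Let $R=2\delta k^{1/3}$, and let $X$ be the set of $x_K\in\MM_k^x(\delta)$ with all $|x_i|\le R$. Then $|X|\ge R^{3k}$, and $R\le t/3$ if $c$ is small. We claim that
\begin{equation}\label{zero}
\int|E^{(0)}|\,dv_K\ge(c\sigma)^k\qquad\text{on }X.
\end{equation}

Choose a perfect matching of $K$. For a pair $(i,j)$ write $v_{i},v_j=u\pm g/2$. Require that $0.99\le|g|\le1$, and that in backward motion the two particles collide with a deflection angle within $0.01$ of $\pi/2$. The collision occurs before time $t$, and these $g$ fill a volume at least $c\e^2/R^2$. With $g'$ the scattered relative velocity, require also $|u-0.7g'/|g'||\le0.01$. Then $|v_i|,|v_j|<1$, while one scattered velocity has modulus larger than $1$.

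Each particle has a deflected and an undeflected path. Require that no path of one pair touches a path of another. Choose the pairs successively. The vector $u$ boosts all four paths of the new pair, and paths from $x_i$ and $x_{i'}$ cannot touch before time $|x_i-x_{i'}|/8$. As in part (f) of Step 2, the excluded $u$ have volume at most
\[
C\max_i\sum_{i'\ne i}\frac{\e^2}{|x_i-x_{i'}|^2}\le C\sigma^2 .
\]
So half of the $u$ remain if $\sigma$ is small.

On the resulting set, $E^{(0)}$ is a product over the pairs. Each factor is $\bar f_2$ at the scattered configuration, which vanishes, minus $\bar f_1\otimes\bar f_1$ at the free one, which is at least $1/4$. Different matchings give disjoint sets. Hence $\int|E^{(0)}|dv_K\ge(k-1)!!\,(c\e^2/R^2)^{k/2}$, which proves \eqref{zero}.

Now apply the two-constants theorem, in the disc $|\xi|<2$ slit along $[1/2,1]$, to
\[
\xi\mapsto|X|^{-1}\int_Xdx_K\int\operatorname{sgn}(E^{(0)})\,\xi^{-k}E_K(t)\,dv_K .
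\]
This function is bounded by $(C\sigma)^k$ and is at least $(c\sigma)^k$ at $0$. So its modulus is at least $(c'\sigma)^k$ at some $\xi\in[1/2,1]$. This is the first claim. For the second, take $\delta=(c_1/k)^{1/3}$ with $c_1$ small. Then $R$ is a constant and $\sigma=c_1^{-1/3}\e\sqrt k$. \qed

\subsection{Concluding remarks}\label{final}

The natural common extension of our two theorems is the bound $(C\e\sqrt k)^k$ in $L^1$, for Gibbs-type data, on $[0,T]$ and for $k$ up to almost $\e^{-2}$. We do not prove it. Step 1 has no restriction on $k$. The restriction comes from the factors $V^{Cn}$ in Step 2, in particular the multiplicity in \eqref{slice}, and from the growth of the thresholds in Step 3.

The states of Proposition \ref{counter} have irregular correlations of high order. We do not know whether the exceptional set is needed for Gibbs-type data.

\appendix

\section{Chaotic states}\label{appA}

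Let $f_0\le G$ with $h\in L^1$. We consider two states. The first is the Gibbs-type state with activity $\e^{-2}f_0$. The second is obtained from the Poisson process of intensity $\e^{-2}f_0$ by deleting every point which has another one within distance $\e$. In both cases, on $\MM_j$,
\[
f_j^\e(0)=f_0^{\otimes j}\,\operatorname{Prob}\big(\text{no point of $\mathcal X$ is within $\e$ of }x_1,\dots,x_j\big).
\]
Here $\mathcal X$ is the Gibbs configuration in the first case and the Poisson process in the second. The r.c.f. of $\mathcal X$ are at most $f_0^{\otimes j}$. By inclusion--exclusion, as in \cite[Appendix A]{PS},
\[
E_K^0=(-f_0)^{\otimes K}\operatorname{Prob}\big(\text{each $x_i$, $i\in K$, is within $\e$ of a point of }\mathcal X\big).
\]
Keep one $x_i$ in each of the $c(K)$ components. The balls of radius $\e$ about these points are disjoint, so the probability is at most $(C\e)^{c(K)}$. After enlarging $C_0$, Hypotheses \ref{H1} and \ref{H2} hold with $\gamma_0=1$ and $\alpha_0=\infty$.

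\section{Bounds on the Boltzmann solution}\label{appB}

Under Hypotheses \ref{H1}, \ref{H3} and \ref{H4}, for $t\le T$ and $0<|y|\le1$,
\begin{equation}\label{prop}
f(t,x,v)+|y|^{-1}|f(t,x+y,v)-f(t,x,v)|\le Ch(x)e^{-\beta|v|^2/4};
\end{equation}
compare \cite[Proposition A.1]{DHM}. Let $u$ be either term on the left, and let $F=C_0e^{-\beta|v|^2}$. With $Q^+$ the bilinear gain term, dropping the damping gives, in the mild sense,
\[
(\partial_t+v\cdot\nabla_x)u\le Q^+(F,u)+Q^+(u,F)+CF\int|v-v_*|\,u(v_*)\,dv_* .
\]
For $b\in[\beta/4,\beta/2]$ the right side sends $e^{-b|v|^2}$ to at most $Ce^{-b|v|^2}$. This follows from conservation of energy and Carleman's representation: under $|B|e^{-b|v_*|^2}d\omega\,dv_*$, each outgoing velocity $w$ has density at most $C/|w-v|$.

Let $\Theta=\max(h,\epsilon)\,e^{-b(t)|v|^2}$, with $\epsilon>0$ and $b(t)=\beta/2-\beta t/(4T)$. Then
\[
(\partial_t+v\cdot\nabla_x)\log\Theta\ge\frac{\beta|v|^2}{4T}-|v|\ge-C .
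\]
The quantity $\sup u/\Theta$ is finite, and Gronwall's lemma bounds it independently of $\epsilon$ and $y$. Letting $\epsilon\to0$ gives \eqref{prop}.

\section{Internal recollisions}\label{appC}

\noindent{\bf Proof of Lemma \ref{internal}.} Stop the process when $\II$ occurs or one of the two bounds fails. Before that there is no recollision, so velocities change only at kicks. Suppose that $\II$ first occurs for $b,b'$. Let $\nu$ be the last kick received by either, say by $b$. Let $p$ be the parent and $g$ the relative velocity at $\nu$. We bound the expected number of creations which can play this role by integrating their rate.

Suppose that $b'$ is the other particle of $\nu$. Then $|g|s'\le2\e$, where $s'$ is the time left in the layer. The rate of such creations is at most $C_*R^5\min(1,\e/s')^4$, whose integral is at most $C_*R^5\e$.

Otherwise $b'$ has moved freely since before $\nu$. The velocity of $b$ must then lie in a cone, whose part in the ball of radius $R$ has volume at most $CR^3\min(1,\e/|x_p-x_{b'}|)^2$. By \eqref{kick}, the rate is at most
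\[
C_*R^4\sum_{p\ne b'}\min\big(1,\e/|x_p-x_{b'}|\big)^{4/3}.
\]
On a stretch of time during which $p$ and $b'$ have constant relative velocity $w$, the integral of their term is at most $C\e/|w|$. Every maximal stretch begins with a kick. By \eqref{kick}, or by $|B|\le|g|$ for a parent and its child, the integral of $|B|/|w|$ over that kick is at most $CR^3$. There are at most $R$ parents and $2R$ affected pairs. So the expected sum of $1/|w|$ over all stretches is at most $C_*R^5$, and the total is at most $C_*R^9\e$. The same proof applies to the Enskog flow. \qed

\noindent{\bf Proof of Lemma \ref{defect}.} The function $g_{\ell-1}$ has a Gaussian bound with weight $h$. When $g_\ell$ is a Boltzmann solution, so do the difference quotients of $g_{\ell-1}$ in $x$. This follows from the hypotheses in case (S), and from \eqref{prop} in case (L).

Use Lemma \ref{process} with one layer, one root in a fixed state, and a large fixed $\lambda$. For $\tau$ small, the absolute integrand of the hard sphere or Enskog series with data $g_{\ell-1}^{\otimes(1+n)}$ is at most
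\[
Ch(x)\,e^{-2n-2\beta_1\HH}\,d\PP
\]
for some $\beta_1>0$. The terms with $n>M_\ell$ gain a factor $e^{-M_\ell}\le\e$. The hard sphere and Enskog integrands coincide unless $\II$ occurs in the respective flows, and that event gains a factor $C\e$ by Lemma \ref{internal}. Finally, the Enskog and Boltzmann flows have the same velocities and the same root trajectory, and the other positions differ by at most $n\e$. So the difference of their integrands gains a factor $Cn^2\e$. The bounds on $e_\ell$ and $g_\ell$ follow. \qed

\section{Proof of Proposition \ref{counter}}\label{appD}

Let $\alpha_0=1/20$ and $n=\lceil\e^{-\alpha_0}\rceil$. We add to the Gibbs-type state a very unlikely group of $n+1$ particles which steers one of them into a tiny cube.

\step{(a) Many trajectories.} Construct a random backward flow of duration $t$, with one root uniform in $\{|x|,|v|\le1\}$. For the $\nu$-th creation, choose the parent uniformly and the time uniformly in $[(\nu-1)t/n,\nu t/n]$. Choose $(\omega,v)$ uniformly among those for which $B_\nu\ge c$ and $v$ and both scattered velocities lie in the unit ball. By compactness, this set has measure at least $c$ for a small absolute $c$.

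Prolong each child freely back to $s=0$. Each creation thus adds three straight lines in space--time to the line of its parent. We ask that their velocities differ by at least $\e^{1/4}$ from each other and from those of all earlier lines. We also ask that they stay at distance larger than $\e$ from all earlier lines except that of the parent.

Suppose that this holds so far. The parent is within $\e^{1/2}$ of a given other line at the creation time with probability $O(n\e^{1/4})$. If it is not, each condition excludes a set of velocities of volume $O(\e^{3/4})$, which has probability $O(\e^{1/4})$ by \eqref{kick}. So the construction fails with probability $O(n^3\e^{1/4})=o(1)$.

A successful construction is a true trajectory of $n+1$ spheres with exactly $n$ collisions, and it is determined by its initial datum. By (F4), these data form a set $\mathcal U$ with
\[
|\mathcal U|\ge\tfrac12\,\e^{2n}\,n!\,(c^2t/n)^n\ge\e^{2n}(c't)^n .
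\]
On $\mathcal U$ we have $|x_b|\le t+2$ and $|v_b|\le1$. At most two labellings of a configuration belong to $\mathcal U$, since the root takes part in the latest collision and determines the other labels.

\step{(b) Every particle matters.} For each $b$, the derivative of $x_1(t)$ with respect to the initial state $z_b$ is nonzero almost everywhere on $\mathcal U$. Indeed, for given parents this derivative is a rational function of the parameters. It is enough to find one value of the parameters where it does not vanish, ignoring all inequalities and all other contacts.

Follow the chain of collisions leading from $b$ to the root. A displacement $y$ of one incoming particle is split between the two outgoing particles as $\omega(\omega\cdot y)$ and $y-\omega(\omega\cdot y)$. Between collisions the displacement is affine in time. Each partner along the chain is unperturbed, and its whole past can be translated and boosted at will. So the times and the vectors $\omega$ can be chosen successively to keep the displacement nonzero up to time $t$.

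Replace $\mathcal U$ by a compact subset, of at least half its measure, near which the flow is smooth and all these derivatives are nonzero.

\step{(c) The perturbation.} For a cube $\Box$, let $\mathcal U_\Box$ be the part of $\mathcal U$ where $x_1(t)\in\Box$. There are arbitrarily small cubes with $|\mathcal U_\Box|\ge c|\mathcal U||\Box|$. Fix $D_0=2/(c't)$. Add to the Gibbs-type state the symmetrization of the measure with density $(\e^{-2}D_0)^{n+1}\mathbf 1_{\mathcal U_\Box}$, and reduce the Gibbs part to keep total mass one.

The added part contributes at most $2D_0^{n+1}$ to $f_{n+1}^\e(0)$, on a bounded set, and nothing to higher orders. By (b) and compactness, the sections of $\mathcal U_\Box$ in each variable $z_b$ have measure tending uniformly to zero as $\Box$ shrinks. So, at fixed $\e$, the added mass and the changes in all $f_j^\e(0)$ with $j\le n$ can be made arbitrarily small. Our hypotheses therefore hold with $C_0$ large and independent of $\e$. Those of \cite{PS} hold too, since the Gibbs-type state satisfies them \cite[Appendix A]{PS}.

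On the other hand, the average of $\int f_1^\e(t)\,dv$ over $\Box$ is at least
\[
c\,\e^2(\e^{-2}D_0)^{n+1}\e^{2n}(c't)^n=cD_0\,2^n .
\]
This tends to infinity, while $\int f(t)\,dv$ is bounded. \qed

\end{document}
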